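# Polynomial residual finiteness growth: linearity, a Tits alternative, and a sharp gap theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finitely generated linear groups have polynomially bounded residual finiteness growth. We prove a converse: a group with polynomially bounded growth is linear over a finite product of fields, modulo a union of virtually solvable normal subgroups. An example shows that this kernel cannot be omitted. It follows that these groups satisfy the Tits alternative, and that a finitely generated acylindrically hyperbolic group is linear if and only if its growth is polynomially bounded. We then prove the conjecture that polylogarithmic growth characterizes virtually nilpotent groups, in a sharp form. A group is virtually nilpotent if and only if its residual finiteness growth is strictly smaller than that of $\mathbb Z\wr\mathbb Z$, which we show is $n^{1+o(1)}$.

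## 1. Introduction

Let $G$ be a finitely generated group with word length $|\cdot|$. Following Bou-Rabee [B10], let $\mathrm{RF}_G(n)$ be the least $m$ such that every nontrivial element of length at most $n$ survives in a quotient of order at most $m$. This function takes finite values exactly when $G$ is residually finite.

Write $f\preceq g$ if $f(n)\le Cg(Cn)$ for some $C$ and all large $n$, and $f\simeq g$ if $f\preceq g\preceq f$. If $H\le G$ is finitely generated, then $\mathrm{RF}_H\preceq \mathrm{RF}_G$ [B10].

Bou-Rabee proved polynomial upper bounds for certain arithmetic groups and polylogarithmic upper bounds for nilpotent groups. We study the converse problem: what do such bounds imply about a group?

### Previous results

*Linearity.* Bou-Rabee and McReynolds proved that $\mathrm{RF}_G$ is polynomially bounded for every finitely generated linear group, over any field [BM15]. They proved a converse for hyperbolic groups, and for uniformly malabelian groups with an element of infinite order [BM16]. That converse uses two larger functions, in which the target groups must be finite simple groups or full groups $\mathrm{GL}_n(q)$. Koberda and Pengitore [KP] give related criteria for automorphism groups of malabelian groups, also using restricted families of finite quotients.

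*Nilpotence.* Deré and Matthys conjecture that $G$ is virtually nilpotent if and only if $\mathrm{RF}_G\simeq\log^k$ for some $k$ [DM1, Conjecture 1]. Bradford [GAGTA, §1] asks which polynomially bounded growth types can occur. Deré, Matthys and Vandeputte [DMV] proved that virtually nilpotent groups have growth $\log^k$ with $k$ an integer. The reverse implication was known for linear groups [BM11] and virtually residually solvable groups [B11]. For a class of minimax groups, [DM2] gives a linear lower bound in the case that is not virtually nilpotent.

*Free groups.* The best known bounds, due to Bradford–Thom [BrT] and Bou-Rabee [B10], are
$$n^{3/2}/(\log n)^{9/2+\varepsilon}\preceq \mathrm{RF}_{F_2}(n)\preceq n^3. \tag{1}$$

### New results

**Theorem A (linearity).** For every $\beta$ there is an integer $d$ with the following property. If $G$ is finitely generated and $\mathrm{RF}_G(n)\preceq n^\beta$, then $G$ has a normal subgroup $N$ such that:

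1. $G/N$ embeds in $\mathrm{GL}_d(K_1)\times\dots\times \mathrm{GL}_d(K_s)$ for finitely many fields $K_i$;
2. the normal closure in $G$ of every finite subset of $N$ is virtually solvable.

Section 7 shows that $N$ cannot always be taken trivial, or even virtually solvable.

**Corollary B.** Let $G$ be finitely generated.

1. If $G$ has no nontrivial finite or abelian normal subgroup, then $\mathrm{RF}_G$ is polynomially bounded if and only if $G$ is linear over a finite product of fields.
2. If $G$ is hyperbolic or acylindrically hyperbolic, then $\mathrm{RF}_G$ is polynomially bounded if and only if $G$ is linear over a field. This applies to mapping class groups of closed orientable surfaces.
3. The growth of $\mathrm{Aut}(F_n)$ for $n\ge3$, and of $\mathrm{Out}(F_n)$ for $n\ge4$, is not polynomially bounded.

**Theorem C (Tits alternative).** A finitely generated group with polynomially bounded residual finiteness growth either contains $F_2$ or is virtually solvable.

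In particular, no infinite torsion group and no group of intermediate word growth has polynomially bounded residual finiteness growth.

**Theorem D (growth below $n^{3/2}$).** Let $G$ be finitely generated, with $\mathrm{RF}_G(n)\preceq n^\beta$ for some $\beta<3/2$. Then $G$ is virtually solvable, and it is either virtually nilpotent or contains $\mathbb Z\wr\mathbb Z$.

**Theorem E (sharp gap).** We have
$$n/\log n\preceq \mathrm{RF}_{\mathbb Z\wr\mathbb Z}(n)\preceq n\log^3 n. \tag{2}$$
For a finitely generated residually finite group $G$, the following are equivalent:

1. $G$ is virtually nilpotent;
2. $\mathrm{RF}_G\simeq\log^k$ for some integer $k\ge0$;
3. $\mathrm{RF}_G(n)=o(n/\log n)$;
4. $\mathrm{RF}_G\preceq \mathrm{RF}_{\mathbb Z\wr\mathbb Z}$ and $\mathrm{RF}_G\not\simeq \mathrm{RF}_{\mathbb Z\wr\mathbb Z}$.

The implication from 1 to 2 is [DMV]. Theorem E completes the proof of the Deré–Matthys conjecture. Bounds for $\mathbb Z\wr\mathbb Z$ were requested in [DFP].

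The proofs use the classification of finite simple groups, the solution of the restricted Burnside problem, and a diameter theorem of Breuillard and Tointon. The ideas of using iterated commutators as common multiples, and of bounding Lie rank through element orders, come from [BM11, BM16]. Our treatment of solvable radicals follows the approach of [Th].

## 2. Small prime quotients

Fix a finite symmetric generating set $S$ of $G$ containing $1$. We write $x^y=y^{-1}xy$, and $M^{(j)}$ for the $j$th derived subgroup of $M$. Quotients of $G$ with the same kernel are identified. Let $G(m)$ be the intersection of the normal subgroups of index at most $m$. It has finite index, and
$$1\ne w\in G(m)\quad\Longrightarrow\quad m<\mathrm{RF}_G(|w|). \tag{3}$$

A finite group is *monolithic* if it has a unique minimal normal subgroup, its socle. We call it *prime* if this socle is nonabelian. Every nontrivial normal subgroup of a prime group contains the socle, which is perfect.

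**Lemma 2.1.** There are integers $j(m)=O(\log\log m)$ such that, if $M\lhd G$ dies in every prime quotient of order at most $m$, then $M^{(j(m))}\le G(m)$.

*Proof.* Let $Q$ be a quotient of order at most $m$. If the image $\bar M$ is not solvable, then $Q$ has a nonabelian chief factor $A/B$ with $A\le\bar M$. The group $Q/C_Q(A/B)$ is prime and $M$ survives in it, a contradiction. So $\bar M$ is solvable. A solvable group of order at most $m$ has derived length $O(\log\log m)$ [Gl]. ∎

A *balanced commutator of depth $h$* has $2^h$ normal subgroups as entries. For $h=0$ it is its single entry. For $h>0$ it is the commutator subgroup of two balanced commutators of depth $h-1$. It is contained in each of its entries.

The next lemma replaces the malabelian hypothesis of earlier work.

**Lemma 2.2.** Suppose $\mathrm{RF}_G$ is polynomially bounded. Let $J\ne1$ be a balanced commutator of depth $h$ whose entries are normally generated by elements of length at most $L$, where $L\ge1$. Then $J$ contains a nontrivial element of length $O(4^h(L+h))$. The implied constant depends only on $G$ and $S$.

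*Proof.* Let $w$ be a shortest nontrivial element of $J$, and put $n=|w|$. Choose a quotient $Q$ in which $w$ survives, with $|Q|\le \mathrm{RF}_G(n)$. Put $r=\lfloor\log_2|Q|\rfloor$.

For $Y\subseteq G$, consider the images in $Q$ of the groups $\langle y^g:y\in Y,\ |g|\le i\rangle$. They increase with $i$, and once two consecutive terms agree, that term is normal. Hence the term with $i=r$ is the normal closure of $\bar Y$.

Suppose $\bar X$ and $\bar Y$ normally generate $A,B\lhd Q$. Then $[A,B]$ is normally generated by the images of
$$[x,y^g],\qquad x\in X,\ y\in Y,\ |g|\le r.$$
Indeed, modulo these elements $\bar X$ centralizes $B$, and hence so does $A$. If the elements of $X\cup Y$ have length at most $l$, these commutators have length at most $4l+4r$.

By induction on depth, $\bar J$ is normally generated by images of elements of $J$ of length at most $4^h(L+2r)$. Since $\bar J\ne1$, one of these elements is nontrivial. By minimality of $n$,
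$$n\le 4^h\bigl(L+2\log_2\mathrm{RF}_G(n)\bigr).$$
For $u=n/4^h$ this gives $u\le L+O(h+\log(u+2))$. Hence $u=O(L+h)$. ∎

**Proposition 2.3.** Suppose $\mathrm{RF}_G(n)\preceq n^\beta$, where $\beta\ge1$.

(a) If $k$ elements of length at most $L$ all survive in one prime quotient, then they all survive in one prime quotient of order $O((kL)^{4\beta})$.

(b) If $M$ is the normal closure of a finite set and survives in only finitely many prime quotients, then $M$ is virtually solvable.

*Proof.* (a) Let the elements survive in the prime quotient $P$. Form a balanced commutator $J$ of their normal closures, repeating entries if necessary, with depth $h$ satisfying $2^h<2k$.

Suppose $m\ge16$ and every prime quotient of order at most $m$ kills one of the elements. By Lemma 2.1, $J^{(j(m))}\le G(m)$. This group is nontrivial, because its image in $P$ contains the socle. It is a balanced commutator of depth $h+j(m)$. By Lemma 2.2 it contains a nontrivial element of length at most $k^3L(\log m)^{O(1)}$. Now (3) gives
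$$m\le (kL)^{3\beta}(\log m)^{O(1)}.$$
Thus $m^{3/4}=O((kL)^{3\beta})$, which proves (a).

(b) Let $M_0$ be the intersection of $M$ with the kernels of all prime quotients. It has finite index in $M$. We first check that it is finitely normally generated in $G$.

Let $X$ be a finite normal generating set of $M$. Choose a transversal $T\ni1$ of $M_0$ in $M$, and write $\hat u\in T$ for the representative of $u$. Let $M_1\le M_0$ be the normal closure of the finite set
$$\{u\hat u^{-1}:u\in X\cup TT\cup T^S\}.$$
The image of $T$ in $G/M_1$ is a finite normal subgroup containing the image of $X$. Hence $[M:M_1]\le|T|$, and so $M_1=M_0$.

By Lemma 2.1, $M_0^{(j(m))}\le G(m)$ for every $m$. If this group is nontrivial, Lemma 2.2 and (3) give $m\le(\log m)^{O(1)}$. This fails for large $m$, so $M_0$ is solvable. ∎

## 3. Element orders and diameters

Write $\operatorname{meo}(R)$ for the maximal element order of a finite group $R$. For a power $q$ of a prime $p$, put
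$$\Gamma \mathrm L_n(q)=\mathrm{GL}_n(q)\rtimes \mathrm{Gal}(\mathbb F_q/\mathbb F_p).$$

We use the following standard consequences of the classification, for a nonabelian finite simple group $T$.

- **(S1)** $|\mathrm{Out}(T)|=O(\log|T|)$.
- **(S2)** Given $\varepsilon>0$, every sufficiently large $T$ with $\operatorname{meo}(T)>|T|^\varepsilon$ is of Lie type, with rank bounded in terms of $\varepsilon$.
- **(S3)** If $T$ is of Lie type, then $\mathrm{Aut}(T)$ has a subgroup of index at most $6$ that contains $T$ and embeds in $\Gamma\mathrm L_n(q)$. Here $q\le|T|$, and $n$ is bounded in terms of the rank.

For (S2), see [BM16, §2]. For (S1) and (S3), see the description of automorphisms in [GLS, §2.5]. The subgroup in (S3) is generated by the inner-diagonal and field automorphisms, acting on the adjoint module.

**Lemma 3.1.** Let $R$ be a prime group. As $|R|\to\infty$:

(a) $\operatorname{meo}(R/\operatorname{soc}R)=|R|^{o(1)}$;

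(b) every connected Cayley graph of $R$ has diameter $|R|^{o(1)}$.

*Proof.* Write $\operatorname{soc}R=T^k$. Then $R/T^k\le \mathrm{Out}(T)\wr \mathrm{Sym}(k)$, so
$$\operatorname{meo}(R/T^k)\le|\mathrm{Out}(T)|\cdot\operatorname{meo}(\mathrm{Sym}(k)).$$
Part (a) follows from (S1), the inequality $k\le\log_2|R|$, and Landau's bound $\operatorname{meo}(\mathrm{Sym}(k))\le\exp(O(\sqrt{k\log k}))$.

For (b) we use [BT, Theorem 4.1(3)]. It implies that a sufficiently large finite group $R$ with a Cayley graph of diameter $\gamma\ge|R|^\varepsilon$ has a normal subgroup $R_0$ of index at most $C_\varepsilon$ with a cyclic quotient of order at least $c_\varepsilon\gamma$. If $R$ is prime and large, then $R_0$ contains the socle, which dies in this cyclic quotient. Thus $c_\varepsilon|R|^\varepsilon\le\operatorname{meo}(R/\operatorname{soc}R)$, contradicting (a). ∎

Because of field automorphisms, prime groups with elements of large order need not be linear of bounded degree. The next lemma describes them.

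**Lemma 3.2.** For each $\varepsilon\in(0,1)$ there is an integer $D$ with the following property. Let $R$ be prime with $\operatorname{meo}(R)>|R|^\varepsilon$. Then there are a normal subgroup $R_0$ of index at most $D$ and homomorphisms $\chi_1,\dots,\chi_D$ from $R_0$ onto one cyclic group, whose order we denote by $f(R)$, such that:

(a) $R$ has a faithful linear representation of degree at most $D^2f(R)$;

(b) if $z\in R_0$ and every $\chi_i(z)$ has order at least $b$, then $z$ has order at most $|R|^{D^2/b}\log_2|R|$.

*Proof.* We first find $R_0\supseteq\operatorname{soc}R$ and a homomorphism $\rho:R_0\to\Gamma\mathrm L_D(q)$ that is nontrivial on the socle, with $q\le|R|$. For $R$ of bounded order, take $R_0=R$ and the regular representation over $\mathbb F_2$.

For large $R$ with socle $T^k$, Lemma 3.1(a) gives
$$\min\{|T|,\operatorname{meo}(T)^k\}\ge\operatorname{meo}(T^k)>|R|^{\varepsilon/2}\ge|T|^{k\varepsilon/2}.$$
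So $k<2/\varepsilon$, the group $T$ is large, and (S2) shows that it has Lie type of bounded rank. Consider the elements of $R$ that normalize the first factor $T$ and act on it through the subgroup in (S3). They form a subgroup of index at most $6k$ containing the socle. Let $R_0$ be its normal core, and let $\rho$ be given by this action.

Let $\rho_1,\dots,\rho_D$ be the conjugates of $\rho$ under a transversal of $R_0$ in $R$, repeated if necessary. Their common kernel is normal in $R$ and does not contain the socle, so it is trivial. Let $\chi_i$ be the Galois component of $\rho_i$. All the $\chi_i$ have the same cyclic image.

(a) The subgroup $\ker\chi_1$ contains the socle and has index at most $Df(R)$ in $R$. The restriction of $\rho_1$ to it is linear of degree $D$. The induced representation of $R$ is nontrivial on the socle, hence faithful.

(b) Let $b_i$ be the order of $\chi_i(z)$, and put $A_i=\rho_i(z)^{b_i}\in\mathrm{GL}_D(q)$. Since $A_i$ commutes with $\rho_i(z)$, its characteristic polynomial is fixed by $\chi_i(z)$. Its coefficients therefore lie in the subfield of size $q^{1/b_i}$. By Cayley–Hamilton, $A_i$ generates an algebra of size at most $q^{D/b_i}$ over that subfield. So $A_i$ has order at most $q^{D/b}$.

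Each $b_i$ divides $\log_pq$. Hence the order of $z$ divides $(\log_pq)\prod_i\operatorname{ord}(A_i)$, which gives (b). ∎

We also need a fact about linear groups.

**Lemma 3.3.** Let $\Gamma\le\mathrm{GL}_n(K)$ be finitely generated, and let $\Delta\lhd\Gamma$ be a subgroup that is not virtually solvable. Then every coset $z\Delta$ in $\Gamma$ contains an element of infinite order.

*Proof.* We may assume $K$ is algebraically closed. The torsion elements of $\Gamma$ have bounded order. Indeed, their eigenvalues are roots of unity of degree at most $n$ over a fixed finitely generated field, and unipotent torsion elements have bounded order.

Suppose $z\Delta$ consists of torsion elements. Then for some $e\ge1$, the identity $(zh)^e=1$ holds for all $h$ in the Zariski closure of $\Delta$. Let $\mathbf H$ be the identity component of this closure. Its quotient $\mathbf S$ by its solvable radical is a nontrivial semisimple group.

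After multiplying $z$ by an element of $\mathbf H$, we may assume that the automorphism $\theta$ it induces on $\mathbf S$ preserves a Borel subgroup and a maximal torus in it. The identity above gives
$$\theta^{e-1}(h)\cdots\theta(h)h=1\qquad(h\in\mathbf S).$$
But $\theta$ permutes the positive coroots, so it fixes their sum $\lambda$, a nontrivial cocharacter. Thus $\lambda(c)^e=1$ for all $c\in K^\times$, which is impossible. ∎

## 4. Linearity and the Tits alternative

### Proof of Theorem A

We may assume $\beta\ge1$. Put $\varepsilon=1/(13\beta)$, take $D$ from Lemma 3.2, and set
$$b=\lceil 2D^2/\varepsilon\rceil,\qquad \ell=D+2,\qquad f_0=D!\,(\ell\cdot b!)!,\qquad d=D^2f_0.$$
These numbers depend only on $\beta$. **Let $N$ be the intersection of the kernels of all prime quotients of $G$ that embed in $\mathrm{GL}_d$ over some field.** If there are none, put $N=G$.

The group $G/N$ embeds in $\mathrm{GL}_d$ over a product of fields. Since $G$ is finitely generated, all matrix entries lie in a finitely generated subring. This ring is reduced and Noetherian, so it embeds in a finite product of fields. This proves assertion 1.

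Fix $g\in N$, and let $\mathcal P$ be the set of prime quotients in which $g$ survives. By Proposition 2.3(b), assertion 2 follows if $\mathcal P$ is finite for every such $g$. Put
$$\mathcal P'=\{R\in\mathcal P:\operatorname{meo}(R)>|R|^\varepsilon\}.$$
For each $R\in\mathcal P'$, fix data as in Lemma 3.2. Since $g\in N$ survives in $R$, part (a) of that lemma gives $f(R)>f_0$. Implied constants below may depend on $G$ and $g$.

**Step 1: a finite family of test elements.** Put $G_1=G(D)$. For $R\in\mathcal P'$, the group $G_1$ maps into $R_0$, so the $\chi_i$ define homomorphisms on $G_1$. As $G_1$ contains all $D!$-th powers,
$$|\chi_i(G_1)|\ge f(R)/D!. \tag{4}$$
Choose generators $s_1,\dots,s_r$ of $G_1$. For $\nu\in\Omega=\{0,\dots,\ell-1\}^r$, put $z_\nu=s_1^{\nu_1}\cdots s_r^{\nu_r}$. These elements have the following property.

> $(*)$ Let $E\ge1$ be an integer, and let $\chi$ map $G_1$ onto a finite cyclic group of order greater than $(\ell\cdot E!)!$. Then $\chi(z_\nu)$ has order at most $E$ for at most $|\Omega|/\ell$ indices $\nu$.

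Indeed, some $\chi(s_j)$ has order greater than $\ell\cdot E!$. So among $\ell$ indices differing only in coordinate $j$, at most one satisfies $\chi(z_\nu)^{E!}=1$.

Property $(*)$ is unaffected if we multiply each $z_\nu$ by an element of $[G_1,G_1]$.

**Step 2: making the test elements have large order.** Suppose $\mathcal P'$ is infinite. We claim that the $z_\nu$ can be modified in this way, once and for all, so that the following holds.

> $(**)$ For every $E$ there is $P\in\mathcal P'$ in which $z_\nu$ has order greater than $E$ for all but at most $|\Omega|/\ell$ indices $\nu$.

If $f$ is unbounded on $\mathcal P'$, this follows from (4) and $(*)$ with no modification.

If $f$ is bounded, then the groups $P\in\mathcal P'$ embed in groups $\mathrm{GL}_n(K_P)$, with $n$ fixed and each $K_P$ algebraically closed. A nonprincipal ultrafilter on $\mathcal P'$ gives a representation $\pi:G\to\mathrm{GL}_n(K)$, where $K$ is the ultraproduct of the $K_P$.

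The group $\pi(G)$ is not virtually solvable. Otherwise, by the Lie–Kolchin theorem, some normal subgroup $G_2$ of finite index in $G$ would have triangularizable image. Since $G_2$ is finitely generated, its image in almost every $P$ would be triangularizable too. That image is a solvable normal subgroup of a prime group, hence trivial. But only finitely many quotients of $G$ kill $G_2$.

By Tits' theorem [Ti], $\pi(G)$ contains $F_2$, and therefore so does $\pi([G_1,G_1])$. Lemma 3.3 lets us modify each $z_\nu$ so that $\pi(z_\nu)$ has infinite order. For fixed $E$, the finitely many conditions $z_\nu^e\ne1$ with $1\le e\le E$ then hold together in almost every $P$. This proves $(**)$.

**Step 3: $\mathcal P'$ is finite.** Suppose not. Take $E$ large, choose $P$ as in $(**)$, and let $\Omega_E$ be the set of $\nu$ for which $z_\nu$ has order greater than $E$ in $P$. The elements
$$g,\qquad z_\nu^e\quad(\nu\in\Omega_E,\ 1\le e\le E)$$
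all survive in $P$. There are $O(E)$ of them, each of length $O(E)$. By Proposition 2.3(a), they all survive in a prime quotient $R$ of order $O(E^{8\beta})$. In particular $R\in\mathcal P$.

We claim that some $z_\nu$ with $\nu\in\Omega_E$ has order $O(|R|^\varepsilon)$ in $R$. This is immediate if $R\notin\mathcal P'$. If $R\in\mathcal P'$, then by (4) we can apply $(*)$, with $b$ in place of $E$, to each of $\chi_1,\dots,\chi_D$. Since $(D+1)/\ell<1$, there is $\nu\in\Omega_E$ for which every $\chi_i(z_\nu)$ has order greater than $b$. By Lemma 3.2(b), this $z_\nu$ has order at most $|R|^{\varepsilon/2}\log_2|R|$, which proves the claim.

That order exceeds $E$, so
$$E=O(|R|^\varepsilon)=O(E^{8/13}).$$
This is false for large $E$.

**Step 4: $\mathcal P$ is finite.** By Step 3 there is $C_1$ with $\operatorname{meo}(R)\le C_1|R|^\varepsilon$ for all $R\in\mathcal P$.

Suppose $\mathcal P$ is infinite. Its members then have unbounded order. By the solution of the restricted Burnside problem [Z], finite groups with a bounded number of generators and bounded exponent have bounded order. Hence arbitrarily large prime powers $q$ occur as element orders in members of $\mathcal P$.

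For a large such $q$, choose $P\in\mathcal P$ of **least order** among those containing an element of order $q$. Since $|P|\ge q$, Lemma 3.1(b) shows that this element is the image of some $x\in G$ with $|x|\le|P|^\varepsilon$. The elements
$$g,\qquad x^e\quad(1\le e\le C_1|P|^\varepsilon,\ q\nmid e)$$
all survive in $P$. There are $O(|P|^\varepsilon)$ of them, each of length $O(|P|^{2\varepsilon})$. By Proposition 2.3(a), they all survive in a prime quotient $R$ with
$$|R|=O(|P|^{12\beta\varepsilon})=O(|P|^{12/13}).$$
Then $R\in\mathcal P$, and $|R|<|P|$ when $q$ is large.

Let $e$ be the order of $x$ in $R$. We have $e\le C_1|P|^\varepsilon$, and $q\nmid e$ by the minimality of $P$. So $x^e$ is on our list but dies in $R$, a contradiction. ∎

### Proof of Theorem C

Suppose $G$ does not contain $F_2$. Free subgroups lift from quotients, so no quotient of $G$ contains $F_2$. Take $N$ as above. By Theorem A and Tits' theorem, $G/N$ has a solvable normal subgroup of finite index.

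This subgroup dies in every prime quotient of $G/N$. By the definition of $N$, these quotients separate the elements of $G/N$, so the subgroup is trivial. Thus $N$ has finite index and is finitely generated. By assertion 2 of Theorem A, it is virtually solvable. ∎

### Proof of Corollary B

Linearity over a finite product of fields implies a polynomial bound, by [BM15] applied to each factor. We prove the converse statements.

(1) A nontrivial virtually solvable normal subgroup is either finite or has a nontrivial solvable radical. In the second case, the last nontrivial derived term of that radical is an abelian normal subgroup of $G$. So the hypothesis forces $N=1$ in Theorem A.

If, in addition, any two nontrivial normal subgroups of $G$ intersect nontrivially, then one of the maps $G\to\mathrm{GL}_d(K_i)$ is injective.

(2) Elementary hyperbolic groups are linear, and all other hyperbolic groups are acylindrically hyperbolic. We use three facts about acylindrically hyperbolic groups [DGO, Os]:

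- each has a maximal finite normal subgroup;
- their infinite normal subgroups are acylindrically hyperbolic;
- none is abelian or a direct product of two infinite groups.

By residual finiteness, choose $G_0\lhd G$ of finite index meeting the maximal finite normal subgroup of $G$ trivially. The maximal finite normal subgroup of $G_0$ is characteristic, hence trivial. So the nontrivial normal subgroups of $G_0$ are infinite and nonabelian, and any two intersect nontrivially. By the proof of (1), $G_0$ is linear over a field. Inducing the representation shows that $G$ is too.

(3) The subgroup $\mathrm{Inn}(F_n)\cong F_n$ has trivial centralizer in $\mathrm{Aut}(F_n)$, so it meets every nontrivial normal subgroup nontrivially. The nontrivial normal subgroups of $F_n$ are infinite and nonabelian, and any two intersect nontrivially. A polynomial bound would therefore make $\mathrm{Aut}(F_n)$ linear over a field. For $n\ge3$ this contradicts Formanek and Procesi [FP]. Finally, $\mathrm{Aut}(F_{n-1})$ embeds in $\mathrm{Out}(F_n)$. ∎

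## 5. Growth below $n^{3/2}$

Put $\Lambda=\mathbb Z[t,t^{-1}]$. For a maximal ideal $\mathfrak m$, let $p$ and $q$ be the characteristic and size of the finite field $\Lambda/\mathfrak m$. Let $e$ be the multiplicative order of $t$ in this field, so that $e\mid q-1$. Call a polynomial *small* if it is nonzero and has all coefficients in $\{0,\pm1\}$.

The next lemma is a pigeonhole argument in the style of Siegel's lemma.

**Lemma 5.1.** Let $m\ge2$ and $m^{1/3}\le E\le m$. Let $\mathcal M$ be a set of at most $m$ maximal ideals, each with $q\le m$. There is a small polynomial of degree
$$O(E^2\log m+|\mathcal M|\log^3m)$$
that annihilates every $\Lambda$-module of order at most $m$ whose composition factors $\Lambda/\mathfrak m$ each satisfy $e\le E$ or $\mathfrak m\in\mathcal M$.

*Proof.* Put $c_e=\lfloor\log m/\log(e+1)\rfloor$ and $c=c_1$. A module of order at most $m$ is the direct sum of its $\mathfrak m$-primary components. Since $q\ge e+1$, such a component has length at most $c_e\le c$. It therefore suffices to find a small polynomial that is divisible by $(t^e-1)^{c_e}$ for every $e\le E$ and lies in $\mathfrak m^c$ for every $\mathfrak m\in\mathcal M$.

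A polynomial $\sum a_it^i$ is divisible by $(t^e-1)^{c_e}$ if all the sums
$$\sum_{i\equiv r\ (\mathrm{mod}\ e)}a_i\,i^j\qquad(0\le r<e,\ 0\le j<c_e) \tag{5}$$
vanish. To see this, write it as $\sum_r t^rf_r(t^e)$. The vanishing of (5) says that every $f_r$ has a zero of order at least $c_e$ at $1$.

Consider the $2^n$ polynomials of degree less than $n$ with coefficients in $\{0,1\}$. For each, record the sums (5) for all $e\le E$, and its residue modulo $\mathfrak m^c$ for all $\mathfrak m\in\mathcal M$. Each sum lies in $[0,n^{c_e}]$. Since $\mathfrak m$ has two generators, $|\Lambda/\mathfrak m^c|\le q^{c(c+1)/2}\le m^{c^2}$. So the number of possible records is at most
$$(2n)^{\sum_{e\le E}e\,c_e^2}\cdot m^{c^2|\mathcal M|}.$$
Splitting the sum at $e=m^{1/6}$ gives
$$\sum_{e\le E}e\,c_e^2\le m^{1/3}c^2+36E^2=O(E^2).$$
If $n$ is a large enough constant multiple of $E^2\log m+|\mathcal M|\log^3m$, two polynomials have the same record. Their difference is the required polynomial. ∎

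**Lemma 5.2.** Let $R$ be a finite group of order at most $m$, and let $Y\lhd R$ with $R=Y\langle x\rangle$. View $V=Y/Y'$ as a $\Lambda$-module, with $t$ acting as conjugation by $x$. Every composition factor $\Lambda/\mathfrak m$ of $V$ satisfies $qe\le m$. If $R$ is monolithic and $Y'\ne1$, then it also satisfies
$$e\le m^{1/3}\quad\text{or}\quad pqe\le m.$$

*Proof.* Put $B=Y'$. Since $Y$ acts trivially on $V$, we have $e\le|R/Y|$. Hence $|B|\,qe\le m$, which gives the first assertion.

Now let $R$ be monolithic and $B\ne1$. We are done if $e\le|B|$ or if $p$ divides $|B|$. Suppose neither holds.

By Horoševskiĭ's theorem [Ho], every automorphism of a nontrivial finite group $B$ has order less than $|B|$. So $x^a$ centralizes $B$ for some $a$ with $1\le a<e$. Put $C=C_Y(B)$. This group is normal in $R$, and it is nilpotent because $C'\le B\cap C\le Z(C)$.

Since $C_R(B)$ is normal, $[Y,x^a]\le C$. The image of $C$ in $V$ therefore contains $(t^a-1)V$. The latter has order divisible by $p$, because $t^a-1\notin\mathfrak m$. So the Sylow $p$-subgroup of $C$ is a nontrivial normal subgroup of $R$ that meets $B$ trivially. This is impossible in a monolithic group. ∎

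### Proof of Theorem D

By (1), $G$ does not contain $F_2$. By Theorem C it is virtually solvable. Suppose that it is not virtually nilpotent and does not contain $\mathbb Z\wr\mathbb Z$.

**Choosing a two-generator subgroup.** We use a theorem of Groves, in the form proved in [Bre, Theorem 1.6 and §§4–5]. It says that a finitely generated solvable group that is not virtually nilpotent has a subgroup of finite index with a homomorphism $\rho$ to an affine group $K\rtimes K^\times$, for some field $K$, whose image is not virtually nilpotent. Replace $G$ by such a solvable subgroup of finite index.

The image of $\rho$ contains a nontrivial translation. There is also $x\in G$ such that conjugation by $\rho(x)$ multiplies translations by an element $\alpha\in K^\times$ of infinite order.

After replacing $x$ by a power, we may assume that **no small polynomial vanishes at $\alpha$**. This is automatic if $\alpha$ is transcendental over the prime field. Otherwise $\alpha$ is an algebraic number that is not a root of unity, and Kronecker's theorem gives an absolute value with $|\alpha|_v>1$. We take a power with $|\alpha|_v>2$, so that the leading term of any small polynomial dominates.

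Among all $y\in G$ for which $\rho(y)$ is a nontrivial translation, choose one for which
$$Y=\langle y^{x^i}:i\in\mathbb Z\rangle$$
has least derived length $s\ge1$. Put $H=\langle x,y\rangle$. Then $Y\lhd H$ and $\mathrm{RF}_H(n)\preceq n^\beta$.

**Choosing a polynomial.** Let $m$ be large. We define a set $\mathcal M$ of at most $m^{2/3+o(1)}$ maximal ideals.

*Case $s=1$.* Here $Y\cong\Lambda/I$ for an ideal $I$. If $I=0$ then $H\cong\mathbb Z\wr\mathbb Z$, so $I$ contains a nonzero polynomial $h$. Let $\mathcal M$ consist of the maximal ideals containing $h$ with $q\le m^{2/3}$. For each prime $p$ with $h\not\equiv0\pmod p$, at most $\deg h$ of these have characteristic $p$. Each of the finitely many other primes contributes at most $\sum_{p^k\le m^{2/3}}p^k\le 2m^{2/3}$. So $|\mathcal M|=O(m^{2/3})$.

*Case $s\ge2$.* Let $\mathcal M$ consist of all maximal ideals with $pqe\le m$. These satisfy
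$$e\le\min\{q,\,m/(pq)\}\le q^{1/3}\bigl(m/(pq)\bigr)^{2/3}\le m^{2/3}/p.$$
For given $q$ and $e$ there are at most $e$ ideals. For given $q$ there are $m^{o(1)}$ choices of $e\mid q-1$, by the divisor bound. Summing over prime powers $q\le m$ gives $|\mathcal M|\le m^{2/3+o(1)}$.

In either case, apply Lemma 5.1 with $E=m^{1/3}$. We obtain a small polynomial $f=\sum_{i<n}a_it^i$ with $n\le m^{2/3+o(1)}$. Put
$$u=\prod_{i=0}^{n-1}(y^{a_i})^{x^i}.$$
The powers of $x$ telescope, so $u$ has length at most $3n$ in $x$ and $y$. Since $f(\alpha)\ne0$, the image $\rho(u)$ is a nontrivial translation. Let $U\le Y$ be the normal closure of $u$ in $H$. By the minimality of $s$,
$$U^{(s-1)}\ne1.$$

**The contradiction.** We claim that $U^{(s-1)}\le H(m)$. Every finite group is a subdirect product of monolithic quotients. So it suffices to consider a monolithic quotient $R$ of $H$ with $|R|\le m$. Bars denote images in $R$.

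If $s\ge2$ and $\bar Y$ is abelian, then $\bar U^{(s-1)}\le\bar Y'=1$. In all other cases, Lemma 5.2 shows that every composition factor of $\bar Y/\bar Y'$ has $e\le m^{1/3}$ or $\mathfrak m\in\mathcal M$. Hence $f$ annihilates $\bar Y/\bar Y'$, and $\bar U\le\bar Y'$. It follows that $\bar U^{(s-1)}\le\bar Y^{(s)}=1$. This proves the claim.

Apply Lemma 2.2 in $H$, with the fixed depth $s-1$. It gives a nontrivial element of $U^{(s-1)}$ of length $O(n)$. By (3),
$$m\le O(n^\beta)\le m^{2\beta/3+o(1)}.$$
Since $\beta<3/2$, this is false for large $m$. ∎

## 6. Proof of Theorem E

Write $\mathbb Z\wr\mathbb Z=\Lambda\rtimes\langle t\rangle$, with its two standard generators.

**Lower bound in (2).** In a quotient of order at most $m$, every composition factor of the image of $\Lambda$ satisfies $e^2<qe\le m$, by Lemma 5.2. Apply Lemma 5.1 with $E=\sqrt m$ and $\mathcal M=\varnothing$. The resulting polynomial is a nontrivial element of $\mathbb Z\wr\mathbb Z$ of length $O(m\log m)$ that dies in all these quotients. By (3), $\mathrm{RF}_{\mathbb Z\wr\mathbb Z}(n)\succeq n/\log n$.

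**Upper bound in (2).** Let $n$ be large, and consider a nontrivial element of length at most $n$. If it is not in $\Lambda$, it survives in $\mathbb Z/(n+1)$. Otherwise it is a nonzero Laurent polynomial $f$ with exponents in $[-n,n]$, whose coefficients have absolute values summing to at most $n$.

Put $X=\lceil\sqrt n\log n\rceil$ and $K=\lceil10\log X\rceil$. By the Siegel–Walfisz theorem, uniformly for $1\le k\le K$, the number of $e\in(X,2X]$ with $ke+1$ prime is
$$(1+o(1))\frac{kX}{\varphi(k)\log X}\ \ge\ \frac{X}{2\log X}.$$
So there are at least $5X$ such pairs $(k,e)$. The values of $e$ occurring only once account for at most $X$ pairs. Hence there is a set $\mathcal E\subseteq(X,2X]$ of at least $4X/K$ integers $e$, each admitting two distinct primes
$$p_1,p_2\equiv1\pmod e,\qquad p_1,p_2\le2KX+1.$$

Suppose that for some $e\in\mathcal E$, the polynomial $f$ vanishes at all $e$th roots of unity in both $\mathbb F_{p_1}$ and $\mathbb F_{p_2}$. The coefficients of $f\bmod(t^e-1)$ are then divisible by $p_1p_2>n$. They have absolute value at most $n$, so they vanish. Thus the $e$th cyclotomic polynomial divides $f$.

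This cannot happen for every $e\in\mathcal E$, because for an absolute constant $c>0$,
$$\sum_{e\in\mathcal E}\varphi(e)\ge \frac{cX^2}{\log X\,\log\log X}>2n.$$
So $f(\alpha)\ne0$ for some $\alpha\in\mathbb F_p^\times$ of order at most $2X$, with $p\le2KX+1$. The element $f$ survives in the quotient $\mathbb F_p\rtimes\langle\alpha\rangle$, whose order is $O(KX^2)=O(n\log^3n)$.

**The equivalences.** Condition 1 implies condition 2 by [DMV, Theorem A], and 2 clearly implies 3. The lower bound in (2) shows that 3 implies 4.

Assume 4. The upper bound in (2) gives $\mathrm{RF}_G(n)\preceq n^{5/4}$. The group $G$ cannot contain $\mathbb Z\wr\mathbb Z$, since then $\mathrm{RF}_{\mathbb Z\wr\mathbb Z}\preceq\mathrm{RF}_G$. By Theorem D, $G$ is virtually nilpotent. ∎

## 7. The kernel in Theorem A is necessary

**Proposition 7.1.** There is a finitely generated group $G$ with polynomially bounded residual finiteness growth that contains $\mathrm{Alt}(j)$ for infinitely many $j$. No quotient of $G$ by a virtually solvable normal subgroup is linear over a finite product of fields.

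The construction uses B. H. Neumann's products of alternating groups, which were applied to residual finiteness growth in [BS], and Mihailova's fibre product. For the latter, and for Higman's embedding theorem and Britton's lemma, see [LS, Chapter IV].

*Proof.* Let $\mathcal J=\{5^i:i\ge2\}$. For $j\in\mathcal J$, define a surjection $\pi_j:F(a,b)\to\mathrm{Alt}(j)$ by
$$a\mapsto(1\,2\,\cdots\,j),\qquad b\mapsto(1\,2\,3).$$
Put $r_j=[a^{j/5},[b,b^{a^{j-1}}]]$. For $i,j\in\mathcal J$, we have $\pi_i(r_j)\ne1$ exactly when $i=j$:

- If $i<j$, then $\pi_i(a^{j/5})=1$.
- If $i>j$, the two 3-cycles in the inner commutator are disjoint.
- If $i=j$, the inner commutator is nontrivial and moves at most four points. All orbits of $\pi_j(a^{j/5})$ have size five, so the two elements do not commute.

Choose a recursively enumerable, nonrecursive set $\mathcal E\subseteq\mathcal J$. Let $C$ be the normal closure of $\{r_j:j\in\mathcal E\}$ in $F(a,b)$. Then $\pi_j(C)=\mathrm{Alt}(j)$ for $j\in\mathcal E$, and $\pi_j(C)=1$ otherwise.

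By Higman's theorem, there are a finitely generated free group $F$, with a basis containing $a$ and $b$, and a surjection $\psi$ from $F$ to a finitely presented group such that $\ker\psi\cap F(a,b)=C$. The fibre product
$$M=\{(u,v)\in F\times F:\psi(u)=\psi(v)\}$$
is finitely generated, and $M\cap(F(a,b)\times1)=C\times1$.

The group
$$\langle F\times F,\ \tau\mid[\tau,(a,1)]=[\tau,(b,1)]=1\rangle$$
is a right-angled Artin group, hence linear over $\mathbb Z$ [DJ]. So its subgroup $\Gamma=\langle M,\tau\rangle$ has solvable word problem, and $\mathrm{RF}_\Gamma$ is polynomially bounded. By Britton's lemma,
$$\Gamma=\langle M,\tau\mid[\tau,C\times1]=1\rangle.$$

Let $\Phi$ be the free group on $\tau$ and a finite generating set of $M$. Define a surjection $\theta_j:\Phi\to\mathrm{Alt}(j)$ as follows. Send $\tau$ to $(1\,2\,3)$. On the generators of $M$, use the first projection, then the retraction $F\to F(a,b)$, then $\pi_j$. These maps are computable uniformly in $j$. The presentation of $\Gamma$ shows that $\theta_j$ factors through $\Gamma$ if and only if $j\notin\mathcal E$.

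For $j\in\mathcal E$, let $w_j$ be a shortest word that is trivial in $\Gamma$ but has $\theta_j(w_j)\ne1$. If $|w_j|\le j!$ for all but finitely many $j\in\mathcal E$, we could decide membership in $\mathcal E$ by testing all words of length at most $j!$. So the set
$$\mathcal E'=\{j\in\mathcal E:|w_j|>j!\}$$
is infinite. Let $G$ be the image of $\Phi$ in $\Gamma\times\prod_{j\in\mathcal E'}\mathrm{Alt}(j)$.

A word of length at most $n$ that is nontrivial in $G$ but trivial in $\Gamma$ survives in some $\mathrm{Alt}(j)$ with $j\in\mathcal E'$. For any such $j$ we have $j!<n$. Therefore
$$\mathrm{RF}_G(n)\le\max\{\mathrm{RF}_\Gamma(n),\,n\}.$$

For $j\in\mathcal E'$, the same observation shows that the image of $w_j$ in $G$ has finitely many nontrivial coordinates. Its normal closure projects onto each of the corresponding alternating groups. These are pairwise nonisomorphic simple groups, so the normal closure is their full product. Thus $\mathrm{Alt}(j)\le G$.

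For large $j$, this simple subgroup meets any given virtually solvable normal subgroup trivially, so it embeds in the quotient. But large alternating groups do not embed in $\mathrm{GL}_n(K)$ for fixed $n$, whatever the field $K$. They contain elementary abelian 2-groups and 3-groups of rank greater than $n$, and one of these primes differs from the characteristic. By simplicity, they do not embed in a finite product of such linear groups either. ∎
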